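\documentclass[11pt,letterpaper]{amsart}

\usepackage{fullpage}
\usepackage{enumitem}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\E}{E}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\epsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\step}[1]{\par\smallskip\noindent\emph{#1.}}

\begin{document}

\title{Littlewood polynomials with\\ very small peak sidelobe level}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
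The peak sidelobe level of a polynomial with coefficients in $\{-1,+1\}$ is the largest magnitude of a nontrivial aperiodic autocorrelation of its coefficient sequence. How small it can be for degree $n-1$ has been studied since the 1960s, and the best previous upper bound has order $\sqrt n$. We show that, for all sufficiently large $n$, it can be made at most $\sqrt n\,\exp(-(\log n)^c)$, where $c>0$ is an absolute constant. The same polynomials have merit factor exceeding every fixed power of $\log n$, which gives a rate of convergence in Littlewood's problem on the $L_4$ norm.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{aperiodic autocorrelations} of a real polynomial $A(z)=\sum_{j=0}^{n-1}a_jz^j$ are the numbers
\[
C_A(k):=\sum_{j=0}^{n-k-1}a_ja_{j+k}\quad\text{for $0\le k<n$}.
\]
We call $A$ a \emph{Littlewood polynomial} if every $a_j$ is $-1$ or $+1$. The basic problem of binary sequence design is to make the autocorrelations of such a polynomial at nonzero shifts collectively small. Their size is measured either by the \emph{peak sidelobe level} or by the \emph{merit factor},
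\[
M(A):=\max_{0<k<n}\abs{C_A(k)},\qquad
F(A):=\frac{n^2}{2\sum_{0<k<n}C_A(k)^2}=\frac{n^2}{\norm{A}_4^4-n^2},
\]
where $\norm{A}_4$ is the $L_4$ norm on the unit circle. These problems go back to Turyn~\cite{Turyn} and Littlewood~\cite{Littlewood}. The first measure is the more demanding, because $F(A)\ge n/(2M(A)^2)$.

For many years the largest known asymptotic merit factor was $6$, attained by means of the Legendre symbol~\cite{HJ} and the Jacobi symbol~\cite{JS}. It was raised to $6.342\dots$ in~\cite{JKS}. Recent preprints of OpenAI~\cite{OA1},~\cite{OA2} show that there are Littlewood polynomials with $\abs{A(z)}=(1+o(1))\sqrt n$ on the unit circle, so that the merit factor is unbounded. They give no rate of growth. Nor do they bound individual autocorrelations on the scale $\sqrt n$.

Let $M_n$ be the least peak sidelobe level of a Littlewood polynomial of degree $n-1$. Moon and Moser~\cite{MM} proved that $M_n=O(\sqrt{n\log n})$, and a random Littlewood polynomial typically has $M(A)\sim\sqrt{2n\log n}$~\cite{Schmidt}. Whether the order $\sqrt n$ can be reached (see~\cite{JY}) was settled only recently.

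\begin{theorem}[Kasugai~\cite{Kasugai}]
\label{thm:kasugai}
We have $\limsup_{n\to\infty}M_n/\sqrt n<1$. If $n$ is restricted to numbers of the form $2^m-1$, the upper limit is at most $1/\sqrt2$.
\end{theorem}

A heuristic from statistical physics~\cite{EKK} predicts that $\sqrt n$ is the true order of $M_n$. We show that $M_n$ is smaller than this by more than any power of $\log n$.

\section{Results}

Our main result is the following.

\begin{theorem}
\label{thm:main}
There is an absolute constant $c>0$ such that, for every sufficiently large $n$, some Littlewood polynomial $A$ of degree $n-1$ satisfies
\[
M(A)\le\sqrt n\,\exp\big(-(\log n)^c\big).
\]
\end{theorem}

The periodic autocorrelations $C_A(k)+C_A(n-k)$ are then at most twice this bound in magnitude. The definition of the merit factor gives the next statement at once.

\begin{corollary}
The polynomials of Theorem~\ref{thm:main} satisfy
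\[
F(A)\ge\tfrac12\exp\big(2(\log n)^c\big)\quad\text{and}\quad
\norm{A}_4^4\le n^2+2n^2\exp\big(-2(\log n)^c\big).
\]
\end{corollary}

The constant $c$ given by the proof is small, and we have not tried to optimise it. We do not obtain a saving of a fixed power of $n$.

Theorem~\ref{thm:main} is derived from two further results. Write $e(x):=e^{2\pi ix}$. We call a real polynomial $U(z)=\sum_{j=0}^{n-1}u_jz^j$ an \emph{$(n,\eta)$-model} if $\abs{u_j}\le1$ for all $j$, if $\sum_ju_j^2\ge(1-\eta)n$, and if there is a real trigonometric polynomial $H$ of degree at most $\eta n$ such that
\[
H(\theta)\le(1+\eta)n\quad\text{and}\quad\big\lvert\abs{U(e(\theta))}^2-H(\theta)\big\rvert\le\eta n\quad\text{for all real $\theta$}.
\]
Thus $\abs U$ may have deep dips, provided that they are described by a polynomial of low degree.

\begin{theorem}
\label{thm:model}
There is an absolute constant $c_1>0$ such that, for every sufficiently large $n$, there is an $(n,\eta)$-model with $\eta=\exp(-(\log n)^{c_1})$.
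\end{theorem}

The autocorrelations of a model can be far larger than $\sqrt n$. However, they can all be cancelled by a small perturbation.

\begin{theorem}
\label{thm:transfer}
Let $n$ be sufficiently large, let $n^{-1}\le\eta\le(\log n)^{-100}$, and suppose that an $(n,\eta)$-model exists. Then $M_N\le\eta^{1/9}\sqrt N$ for every integer $N$ with $(1+\sqrt\eta)n\le N\le(1+2\sqrt\eta)n$.
\end{theorem}

Theorems~\ref{thm:model},~\ref{thm:transfer} and~\ref{thm:main} are proved in Sections~\ref{sec:model},~\ref{sec:transfer} and~\ref{sec:main}. Most of the work lies in the first of these. The model is a sum of terms, each a product of localised quadratic phases (``pulses'') and a periodic function built from Legendre symbols. We want at most one large term at each frequency. The periodic function provides each pulse with an address in the frequency domain, but a pulse can itself shift the frequency and so make an address unreadable. We therefore multiply $r$ pulses in a cycle, storing the address of each in the coordinates shifted by the next. Slightly more than half of the pulses, by weight, cause no shift. Two typical terms then have a common position without a shift, from which all addresses can be read in turn. The atypical terms have little energy and are spread thinly.

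We end this section by acknowledging the sources of our methods. The plan of building an almost binary function on a torus one variable at a time, and sampling it along quadratic phases, is taken from~\cite{OA1}. Rounding of relaxed coefficients goes back to K\"orner and Kahane~\cite{Kahane}, and the integral formula in Lemma~\ref{lem:chirp} is used in~\cite{BB} and~\cite{OA1}. The arguments of~\cite{OA1} adjust amplitudes with one new variable for each Fourier mode, and separate frequencies by hypergraph matching. We replace both steps, and use no result of~\cite{OA1} or~\cite{OA2}. Lemma~\ref{lem:routing} rests on Valiant's representation of formulae by determinants~\cite{Valiant} and on the randomisation of Ishai and Kushilevitz~\cite{IK}. Lemma~\ref{lem:tiling} is a finite form of Rokhlin's lemma, proved with a random partition as in~\cite{CKR}. Lemma~\ref{lem:legendre} is a variant of McFarland's construction~\cite{McF}.

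\section{Preliminary Results}
\label{sec:prelim}

We write $\T=\R/\Z$ and $\Z_P=\Z/P\Z$. Fourier transforms on $\R^d$ use the kernel $e(-\xi\cdot x)$, and Fourier coefficients on compact groups are taken with respect to probability measure.

We use two standard tail bounds (see~\cite[Thms.~2.8.4 and~6.2.1]{Vershynin}), valid for $t\ge1$ with probability at least $1-4e^{-t}$. By Bernstein's inequality, a sum of independent centred random variables, each of magnitude at most $b$ and of total variance at most $v$, is $O(\sqrt{vt}+bt)$. A linear or quadratic form of variance $v$ in centred jointly Gaussian variables differs from its mean by $O(t\sqrt v)$.

In this section and the next, $n$ is large and
\[
\lambda:=\lfloor(\log n)^{c_0}\rfloor,\qquad\delta:=2^{-\lambda},\qquad\eps:=\delta^{1/2}.
\]
A quantity is \emph{tame} if it is $O(\lambda^K)$ for an absolute constant $K$ independent of $c_0$. A positive quantity is \emph{moderate} if its logarithm is tame. Only finitely many exponents $K$ occur, and we fix $c_0>0$ so small that all our tame quantities are at most $(\log n)^{1/3}$. A quantity is \emph{negligible} if it is $O(n^{-K})$ for every fixed $K$. Note that $1/\delta$ exceeds every fixed power of $\log n$.

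Put $j_0=\lceil\log n\rceil$. Let $g$ be the convolution of the indicator function of $[-\frac12+2\delta,\frac12-2\delta]$ with $j_0$ copies of the uniform probability density on $[-\delta/j_0,\delta/j_0]$. Then $0\le g\le1$ and $\abs{g'}\le\delta^{-2}$, and
\[
g(x)=1\ \text{ for $\abs x\le\tfrac12-3\delta$},\qquad g(x)=0\ \text{ for $\abs x\ge\tfrac12-\delta$}.
\]

\begin{lemma}
\label{lem:chirp}
Let $\delta^{-10}\le\abs W\le n$ and $G_W(\xi)=\int g(x)e(Wx^2/2-\xi x)\,dx$. Then $\abs{G_W(\xi)}\le(1+\delta)\abs W^{-1/2}$ for all real $\xi$. Moreover, $\abs\xi^{3/2}\abs{G_W(\xi)}$ is negligible, uniformly for $\abs\xi\ge(\frac12-\delta)\abs W$.
\end{lemma}

\begin{proof}
Fourier inversion and the Fresnel integral give
\[
\abs{G_W(\xi)}=\abs W^{-1/2}\,\bigg\lvert\int\widehat g(y)\,e(y\xi/W)\,e\big(-y^2/(2W)\big)\,dy\bigg\rvert.
\]
Since $\abs{\widehat g(y)}\le\min(1,(\delta^2\abs y)^{-j_0})$, we have $\int y^{2j}\abs{\widehat g(y)}\,dy\le4\delta^{-4j-2}$ for $1\le j\le j_0/2-1$. Replacing the last exponential by the first $j$ terms of its series therefore changes the integral by at most $4(\pi/\abs W)^j\delta^{-4j-2}\le\delta^j$. What remains is a combination of $g$ and its derivatives at $\xi/W$. The case $j=1$ gives the first claim. The largest $j$ shows that $G_W(\xi)$ is negligible in the stated range. The second claim follows by combining this with the bound $G_W(\xi)=O(W^2/\xi^2)$, obtained by integrating by parts twice.
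\end{proof}

We next tile most of a cyclic group. Call $\tau\in\Z_P^d$ \emph{$T$-free} if $k\cdot\tau\ne0$ for all nonzero $k\in\Z^d$ with $\norm k_\infty\le4T$.

\begin{lemma}
\label{lem:tiling}
Let $P$ be an odd prime, let $K$ and $T\ge2K$ be positive integers, and let $\tau\in\Z_P^d$ be $T$-free, where $d\ge0$. Suppose that $B=-B\subseteq\Z^d\cap[-K,K]^d$ tiles $\Z^d$ by translation. Then there is a set $E\subseteq\Z_P$ such that the $2\abs B\abs E$ elements $\pm(k\cdot\tau+x)$, with $k\in B$ and $x\in E$, are distinct, and
\[
2\abs B\abs E\ge(1-4dK/T)P-(8T+1)^d.
\]
\end{lemma}

\begin{proof}
Put $\Gamma(h)=\{k\cdot\tau:\norm k_\infty\le h\}$ and order the sets $\{y,-y\}\subseteq\Z_P$ at random. The \emph{cell} of $y$ consists of those $x$ for which $y$ belongs to $x+\Gamma(T)$ and strictly precedes all its other elements. The cells are disjoint, and negation takes the cell of $y$ to that of $-y$. Fix a tiling of $\Z^d$ by translates $t+B$. For one $y$ from each pair $\{y,-y\}$ with $y\ne0$, put $y+t\cdot\tau$ into $E$ whenever $t+B\subseteq[-T,T]^d$ and $y+(t+B)\cdot\tau$ lies in the cell of $y$. The required distinctness is then clear.

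All but at most $(8T+1)^d$ elements $x$ satisfy $2x\notin\Gamma(4T)$. For such $x$, the elements of $x+\Gamma(T+2K)$ are nonzero and lie in different pairs. With probability at least $1-4dK/T$, the earliest of them, say $y$, lies in $x+\Gamma(T-2K)$. In that event $x+\Gamma(2K)$ lies in the cell of $y$, so that $x$ or $-x$ belongs to $B\cdot\tau+E$. Now take expectations.
\end{proof}

Call a map between vector spaces over $\F_2$ of tame dimension \emph{simple} if each output bit is given by a formula of tame size in the input bits, the constant $1$, addition and multiplication. The majority of tamely many bits is simple, since majority has formulae of polynomial size, and a composition of boundedly many simple maps is simple. The following lemma lets us prescribe both the size and the position of Fourier coefficients, in a way that depends nonlinearly on a character.

\begin{lemma}
\label{lem:routing}
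Let $u,D,m,r$ be tame positive integers. Let $s_1,\dots,s_D:\F_2^u\to\F_2$ and $\sigma_1,\dots,\sigma_r:\F_2^u\times(\F_2^2)^D\to\F_2^m$ be simple, and put
\[
\cS(a)=\{b\in(\F_2^2)^D:b_j=0\text{ whenever }s_j(a)=0\}.
\]
Then there are a tame integer $\nu=\nu_1+\dots+\nu_r$, maps $\pi_i:\F_2^{\nu_i}\to\F_2^m$, a set $\cR$ with $2^\lambda\le\abs\cR\le2^\nu$, and functions $\chi_{R,a}:\F_2^\nu\to\{-1,+1\}$ for $R\in\cR$ and $a\in\F_2^u$, with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For fixed $R$ and $v$, the function $a\mapsto\chi_{R,a}(v)$ is, up to sign, a character of $\F_2^u$.
\item Every nonzero Fourier coefficient of $\chi_{R,a}$ has square $\abs\cR\,2^{rm-\nu}/\abs{\cS(a)}$.
\item For fixed $a$ and $\beta=(\beta_1,\dots,\beta_r)$, the number of $R$ with $\widehat\chi_{R,a}(\beta)\ne0$ equals the number of $b\in\cS(a)$ such that $\sigma_i(a,b)=\pi_i(\beta_i)$ for all $i$.
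\end{enumerate}
\end{lemma}

\begin{proof}
Call an $h\times h$ matrix over $\F_2$ \emph{special} if its subdiagonal entries are $1$ and all entries below these are $0$. We need three facts.

First, a simple function with values in $\F_2$ is the determinant of a special matrix of tame size with affine entries. Indeed, series and parallel composition express a formula as a sum, over the paths from $0$ to $h$ in an acyclic graph on $\{0,\dots,h\}$, of products of affine edge labels. With the vertices in topological order, take the label of the edge from $i-1$ to $j$ as entry $(i,j)$ for $i\le j$. By adding vertices with no outgoing edge, we may arrange that $h>\lambda$ and that every input variable is an entry.

Second, consider the pairs $(R',R'')$ of upper unitriangular matrices in which $R''$ differs from the identity only in its last column. They act on special matrices by $M\mapsto R'MR''$. Using the subdiagonal as pivots, we can clear every entry on or above the diagonal except the top right one, which becomes $\det M$. There are $2^{h(h+1)/2-1}$ pairs and equally many special matrices of given determinant. Hence $(R',R'')\mapsto R'MR''$ is a bijection onto the special matrices of determinant $\det M$.

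Third, the function $(x,y)\mapsto(-1)^{x^TMy}$ has spectrum $\operatorname{im}M\times\operatorname{im}M^T$, on which its coefficients have magnitude $2^{-\operatorname{rank}M}$. For special $M$, call the last $h-1$ coordinates of the first factor and the first $h-1$ of the second \emph{free}, and the remaining two \emph{extra}. If $\det M=0$, the spectrum is parametrised by the free coordinates. If $\det M=1$, the extra coordinates are arbitrary as well.

Now write $s_j(a)=\det M_j(a)$ and $\phi_a=\prod_j(-1)^{x_j^TM_j(a)y_j}$, and let $f$ be the total number of free coordinates. For a frequency $\kappa$, let $b_j$ be $s_j(a)$ times its $j$th pair of extra coordinates. The spectrum of $\phi_a$ is parametrised by $b\in\cS(a)$ and the free coordinates, and its coefficients have square $2^{-f}/\abs{\cS(a)}$.

Represent each of the $rm$ bits of the $\sigma_i(a,b)$, and each of the $f$ free coordinates, as the determinant of a special matrix that is affine in $(a,\kappa)$. Let $\cR$ be the set of choices of a pair $(R',R'')$ for each of these matrices. Let $E_R(a,\kappa)\in\F_2^\nu$ list the entries on and above the diagonal of the transformed matrices. Then $E_R$ is affine and injective, and $\abs\cR=2^{\nu-rm-f}$. Put the matrices for $\sigma_i$ in the $i$th group of coordinates, and let $\pi_i$ return their determinants. Put the other matrices in the first group. Define
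\[
\chi_{R,a}(v)=\sum_\kappa\widehat\phi_a(\kappa)\,(-1)^{E_R(a,\kappa)\cdot v}.
\]
For fixed $R$ and $v$, the exponent has the form $l(a)+\kappa\cdot z$ with $l$ affine and $z$ independent of $a$. The sum is therefore $(-1)^{l(a)}\phi_a(z)$, which proves (i). Injectivity of $E_R$ gives (ii). For (iii), the vector $\beta$ determines the free coordinates of $\kappa$. By the second fact, each $b$ counted in (iii) gives exactly one $R$ with $E_R(a,\kappa)=\beta$, and the other $b$ give none. By injectivity, different $b$ give different $R$.
\end{proof}

The characters of $\F_2^\nu$ can be imitated on $\Z^2$ by products of Legendre symbols.

\begin{lemma}
\label{lem:legendre}
Let $\nu$ be tame and let $P$ be a moderate prime. There are moderate integers $Q',Q''$ with $P\mid Q''$, and functions $\psi_{j,0},\psi_{j,1}:\Z_{Q'}\times\Z_{Q''}\to\{0,-1,+1\}$ for $1\le j\le\nu$, which are all nonzero outside a set of density $O(\delta)$ and have the following property. With $\psi_\beta=\prod_j\psi_{j,\beta_j}$, the functions
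\[
\psi_\beta(x',x'')\,e(\tau x''/P)\qquad(\beta\in\F_2^\nu,\ \tau\in\Z_P)
\]
have pairwise disjoint spectra, and their Fourier coefficients have squared magnitude at most $(1+O(\nu\delta))2^\nu P/(Q'Q'')$.
\end{lemma}

\begin{proof}
Put $Y=\exp(\lambda^3)$. By the prime number theorem with its classical error term, there are distinct primes $p_j\in(2Y,2(1+\delta)Y)$ and $q_j\in((1-\delta)Y,Y)$ different from $P$. Take $Q'=\prod p_jq_j$ and $Q''=P\prod p_j$. For $\beta\in\{0,1\}$, let $\psi_{j,\beta}(x',x'')$ be the Legendre symbol of $x'+(\beta q_j+y)x''$ modulo $p_j$, where $y$ is the least nonnegative residue of $x'$ modulo $q_j$.

Regard this as a function on $\Z_{q_j}\times\Z_{p_j}^2$. By the evaluation of quadratic Gauss sums, its spectrum consists of the points $(\kappa,\xi,t\xi)$ with $\kappa$ arbitrary, $\xi\ne0$ and $\beta q_j\le t<(\beta+1)q_j$. The coefficients there have squared magnitude $1/(p_jq_j^2)$. The spectra for the two values of $\beta$ are disjoint because $2q_j<p_j$. The lemma follows from the Chinese remainder theorem and $p_j/q_j=2+O(\delta)$.
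\end{proof}

Our main tool is the following system of pulses.

\begin{proposition}
\label{prop:pulses}
There are a moderate prime $P$, a tame integer $u$, and a set $\cL$ of moderate size, whose elements are called \emph{pulses}, as follows. Each pulse $\ell$ is either \emph{good} or \emph{bad}. It has a \emph{label} $\tau(\ell)\in\Z_P$, a \emph{type} $a(\ell)\in\F_2^u$, an open square $\Omega(\ell)\subset\R^2$ of side $\frac12$, a binary \emph{word} of tame length $2d(\ell)+1$, and a \emph{weight} $w(\ell)=2^{-2d(\ell)-1}$.
\begin{enumerate}[label=\textup{(P\arabic*)}]
\item The word of $\ell$ (padded with zeros), the number $d(\ell)$ (in unary), and whether $\ell$ is good, are simple functions of $a(\ell)$. If $\ell$ is good, then $\Omega(\ell)\subseteq(-\frac12,\frac12)^2$.
\item For $\xi\in\R^2$ and $y\in\Z_P$, let $\cL(\xi,y)$ consist of the pulses with $\xi\in\Omega(\ell)+\Z^2$ and $\tau(\ell)=y$. The word of one member of $\cL(\xi,y)$ is never a prefix of the word of another. Its members have total weight at most $1$, and its bad members have total weight at most $\frac12-10^{-6}$.
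\end{enumerate}
Moreover, if $\exp(\sqrt{\log n})\le\Lambda\le n$, there are random continuous functions $f_\ell$, supported in $(0,1)^2$, with the following properties.
\begin{enumerate}[label=\textup{(P\arabic*)},start=3]
\item Each $f_\ell$ is a fixed function times a random number of magnitude $1$. These numbers have mean zero and are pairwise orthogonal.
\item We have $\abs{\widehat f_\ell}^2\le(1+O(\eps))w(\ell)/(P\Lambda^2)$ everywhere. Uniformly in $\xi$, the sum of $\abs{\widehat f_\ell(\Lambda(\xi-b))}$ over the $b\in\Z^2$ with $\xi-b\notin\Omega(\ell)$ is negligible.
\item For all $t\in[0,1)^2$, $y\in\Z_P$ and $v\in\F_2^u$, the sum
\[
\Sigma(t,y,v)=\sum_{\ell\in\cL}(-1)^{a(\ell)\cdot v}\,e(\tau(\ell)y/P)\,f_\ell(t)
\]
is real and has magnitude at most $1$, up to a negligible error. We have $\E\Sigma(t,y,v)^2\ge1-O(\eps)$ for all $t$ in a fixed union of moderately many squares, of total area $1-O(\eps)$.
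\end{enumerate}
\end{proposition}

\begin{proof}
Put $L=\lambda^2$, $\rho_q=\delta^{12q}$, $K_q=\delta^{-10}/(2\rho_q)$ and $T=K_L/\delta$. Let $B_1=\Z^0$, let $B_2=\{\pm1,\pm3\}$, and let $B_q=\Z^{q-1}\cap[-K_q,K_q]^{q-1}$ for $3\le q\le L$. Each $B_q$ tiles $\Z^{q-1}$. Choose a prime $P$ between $(8T+1)^{10L}$ and twice that number, and put
\[
N_q=\bigg\lfloor\sqrt{\frac{(1-5L\delta)P}{2\abs{B_q}}}\bigg\rfloor,\qquad V_0=1,\qquad V_q=\frac{2N_qV_{q-1}}{1-6\delta}.
\]
These numbers are moderate, and
\begin{equation}
P=(1+O(L\delta))\,2\abs{B_q}N_q^2,\qquad K_L\sum_{j<q}V_j\le\delta^2V_q.\label{eqn:params}
\end{equation}

\step{An almost binary function}
For $q=1,2$, the only \emph{cube of level $q$} is $\T^{q-1}$. For $q\ge3$, the cubes of level $q$ are the half-open cubes of the grid of side $\rho_q$ in $\T^{q-1}$. A cube of level $q$ projects into one cube of each level $j\le q$, which we call its ancestor. For each cube $X$ of level $q$ we define a function $h_X$ vanishing outside $X$. We put $S_0=0$ and
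\[
\Delta_X(z)=2\Re\big(h_X(z_1,\dots,z_{q-1})e(z_q)\big),\qquad S_q=S_{q-1}+\sum_{X\text{ of level }q}\Delta_X.
\]
We call $X$ \emph{active} if $h_X\ne0$. An active cube will have a bound $\alpha_X$ for $\abs{\widehat h_X}$ and a weight $w_X$, which is a power of $2$ with odd exponent, such that
\begin{equation}
\alpha_X^2\le(1+\eps)\frac{w_XV_q^2}{4P},\quad\text{with equality if $q\ge2$}.\label{eqn:alpha}
\end{equation}
The values of $\alpha_X$ permitted by the equality form a geometric progression of ratio $2$.

At level $1$, take $h_X=\alpha_X=w_X=\frac12$. Then $S_1=\cos2\pi z_1$, and~\eqref{eqn:alpha} follows from~\eqref{eqn:params}. At level $2$, take a permitted $\alpha_X\in(\frac1{64},\frac1{32}]$ and
\[
h_X(z_1)=\alpha_X\big(e(z_1)-e(-z_1)\big)\big(e(2z_1)-e(-2z_1)\big).
\]
This has spectrum $B_2$, and $\abs{\Delta_X}\le16\alpha_X\sin^22\pi z_1\le1-\abs{S_1}$.

At level $q\ge3$, put $s=1-\sup_X\abs{S_{q-1}}$. If $s<\delta$, take $h_X=0$. Otherwise let $x$ be the centre of $X$, and on $X$ put
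\[
h_X(z)=\gamma\prod_{j<q}g\Big(\frac{z_j-x_j}{\rho_q}\Big)\,e\Big(\frac{(z_j-x_j)^2}{2\delta^{10}\rho_q^2}\Big),\qquad\alpha_X=\gamma\big((1+\delta)\delta^5\rho_q\big)^{q-1},
\]
where $\gamma\in(s/4,s/2]$ is chosen so that $\alpha_X$ is permitted. By Lemma~\ref{lem:chirp}, we have $\abs{\widehat h_X}\le\alpha_X$, and the sum of $\abs{\widehat h_X}$ outside $B_q$ is negligible. At every level, $\abs{S_q}\le1$, and each active cube has moderate $\alpha_X$ and satisfies
\begin{equation}
\abs{B_q}\,\alpha_X^2\le(1+O(L\delta))\norm{h_X}_2^2.\label{eqn:flat}
\end{equation}

We claim that
\begin{equation}
\norm{S_L}_2^2\ge1-O(\eps).\label{eqn:energy}
\end{equation}
Let $q\ge3$. The partial derivatives of $S_{q-1}$ are $O(\delta^{-10}/\rho_{q-1})$, so $S_{q-1}$ varies by at most $\delta$ on a cube of level $q$. Fix $(z_1,\dots,z_{q-1})$, and suppose that $s':=1-\abs{S_{q-1}}\ge2\delta$ and that all the factors $g$ above equal $1$ at this point. As a function of $z_q$, the increment $S_q-S_{q-1}$ has mean zero, magnitude at most $s'$, and mean square at least $s'^2/32$. The function $p(x)=\sqrt{1-x^2}$ satisfies $p''\le-(4s')^{-3/2}$ within distance $s'$ of $S_{q-1}$. Hence the mean of $p(S_q)$ over $z_q$ is at most
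\[
p(S_{q-1})-\sqrt{s'}/512\le(1-10^{-3})\,p(S_{q-1}).
\]
At all other points this mean is at most $p(S_{q-1})$, by concavity. These points either lie in a set of measure at most $6L\delta$ or have $p(S_{q-1})\le2\eps$. Therefore $\int p(S_q)\le(1-10^{-3})\int p(S_{q-1})+O(\eps)$. It follows that $\int p(S_L)=O(\eps)$, which implies~\eqref{eqn:energy}.

\step{Windows}
The \emph{core} of a square is the concentric square whose side is smaller by the factor $1-6\delta$. The only \emph{window} of level $0$ is $[0,1)^2$. For $1\le q\le L$, divide the core of each window $J$ of level $q-1$ into $N_q^2$ equal half-open squares, called \emph{quartets}, and divide each quartet into four windows of level $q$. These have side $1/V_q$, and $J$ is their \emph{parent}. For a window $I$ of level $q$ with centre $x$, put $g_I(t)=g(V_q(t_1-x_1))\,g(V_q(t_2-x_2))$. This equals $1$ on the core of $I$.

We assign to each window $I$ of positive level a residue $\tau_I\in\Z_P$, constant on quartets, so that the residues along each chain $I_1\supset\dots\supset I_q$ form a $T$-free vector. Given the chain ending in a window $J$ of level $q-1$, apply Lemma~\ref{lem:tiling} to its vector and to $B_q$. Remove from $E$ the at most $(8T+1)^L$ elements that would destroy freeness. At least $N_q^2$ elements remain, and we assign distinct ones to the quartets of $J$. For $q=2$ we do this only once, for the vector $(1)$, obtaining a residue $\tau'$ for each position of a quartet. In every $J$ of level $1$ we then give the quartet in that position the residue $\tau_J\tau'$.

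Give the four windows of each quartet the four different sign vectors $o_I\in\{-1,+1\}^2$. For a sign vector $o$, let $\Box_o$ be the open square with opposite corners $0$ and $o/2$. If $I$ has level $q$, lower left corner $x$ and sign vector $o$, put
\[
\Phi_I(t)=\tfrac14V_q\big(o_1(t_1-x_1)^2+o_2(t_2-x_2)^2\big)-3\omega_I\cdot t.
\]
Here $\omega_I=0$ unless $q=2$. For $q=2$ we take $\omega_I=\nabla\Phi_J(t^*)$, where $J$ is the parent of $I$ and $t^*$ is the centre of its quartet. Thus $\nabla\Phi_I$ maps the interior of $I$ onto $\Box_o-3\omega_I$. Call $I$ \emph{good} if it has level $1$, or if it has level $2$ and satisfies $o_I=o_J$ and $\norm{\omega_I}_\infty\le\frac1{12}$.

\step{Words}
Consider the pairs $(J,X)$ in which $J$ is a window of level $q-1$ and $X$ is an active cube of level $q$. Give such a pair the weight $w_X$. For $q=1$ there is one pair, of weight $\frac12$. For $q\ge2$ there are at most $V_{q-1}^2$ windows $J$, and~\eqref{eqn:params}, \eqref{eqn:alpha} and~\eqref{eqn:flat} give
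\[
V_{q-1}^2w_X\le\frac{P\alpha_X^2}{(1+\eps)N_q^2}\le2\norm{h_X}_2^2=\norm{\Delta_X}_2^2.
\]
The $\Delta_X$ are orthogonal, so the pairs with $q\ge2$ have total weight at most $\norm{S_L}_2^2-\frac12\le\frac12$. By the converse of Kraft's inequality, we can assign to the pairs binary words of lengths $-\log_2w_X$, none a prefix of another. The same calculation shows that the pairs with $q=2$ have total weight $W_2=(8+o(1))\alpha_X^2\ge1/600$.

For a window $I$ and an active cube $X$ of the same level, let the \emph{record} $\operatorname{rec}(I,X)$ consist of the bit $1$, a bit stating whether $I$ is good, the word of $(J,X)$ for the parent $J$ of $I$, and the number $d$ in unary, where $w_X=2^{-2d-1}$. Pad the last two fields to fixed tame lengths. If $X$ is not active, let the record be zero.

\step{Pulses}
A pulse of level $q$ is a triple $\ell=(I,X,k)$, where $I$ is a window and $X$ is an active cube of level $q$, and $k\in B_q\times\{-1,+1\}$. It is good if $I$ is good, and its word is the one in $\operatorname{rec}(I,X)$. Let $I_j$ and $X_j$ be the ancestors of level $j$, and let $t^*$ be the centre of the quartet of $I$. The type $a(\ell)$ has $L$ registers. The $j$th is $k_j\operatorname{rec}(I_j,X_j)$ modulo $2$ for $j\le q$, and zero for $j>q$. Take independent uniform variables $\varphi_{I,X}\in\T$, one for each window and cube of equal level, and put
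\begin{align*}
\tau(\ell)&=\sum_{j\le q}k_j\tau_{I_j},\qquad\qquad
\Omega(\ell)=k_q(\Box_{o_I}-3\omega_I)+\sum_{j<q}k_j\nabla\Phi_{I_j}(t^*),\\
f_\ell(t)&=\widehat\Delta_X(k)\,g_I(t)\,e\bigg(\sum_{j\le q}k_j\big(\Lambda\Phi_{I_j}(t)+\varphi_{I_j,X_j}\big)\bigg).
\end{align*}

\step{Properties \textup{(P1)} and \textup{(P3)}}
The record of $(I,X)$ is the last register of $a(\ell)$ that begins with $1$, and so is a simple function of the type. A pulse of level $1$ has $\Omega(\ell)=\pm\Box_{o_I}$. A good pulse of level $2$ has $\Omega(\ell)=\pm(\Box_{o_I}-j\omega_I)$ with $j\in\{0,2,4,6\}$, and $j\omega_I$ lies in the closure of $\Box_{o_I}$. This proves (P1). Different pulses involve different nontrivial characters of the variables $\varphi_{I,X}$, which proves (P3).

\step{Property \textup{(P2)}}
Fix a pair $(J,X)$. By the choice of residues, the label of a pulse belonging to this pair determines $k$ and the quartet. The four remaining squares $\Omega(\ell)$ are disjoint modulo $\Z^2$. Each pair therefore contributes at most one pulse to $\cL(\xi,y)$. This proves everything except the bound for bad pulses.

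A pulse of level $2$ has label $\tau_J(k_1+k_2\tau')$, where $k_1+k_2\tau'\ne0$. The residues $\pm\tau_J$, taken over the quartets of level $1$, are distinct. Hence $y$, the set $\{k,-k\}$ and $\tau'$ together determine $k$ and $\tau_J$, if these exist at all. Once $o_J$ is also given, $\xi$ determines $o_I$. Thus each of the $16N_2^2$ triples $(\{k,-k\},\tau',o_J)$ contributes at most one pulse.

For at least $N_2^2/40$ values of $\tau'$, the quartet is so close to the lower left corner of its parent that $\norm{\omega_I}_\infty\le\frac1{12}$. Take such a value and $k=\pm(3,1)$. Then $\Omega(\ell)=k_2\Box_{o_I}$, so $\xi$ determines $o_I$ independently of $o_J$. The triple with $o_J=o_I$ gives no bad pulse. So $\cL(\xi,y)$ has at most $(16-\frac1{40})N_2^2$ bad pulses of level $2$. There are $4N_1^2=(16+o(1))N_2^2$ pairs with $q=2$, all of equal weight. These bad pulses therefore have weight at most $(1-\frac1{700})W_2$, and all bad members of $\cL(\xi,y)$ have weight at most $\frac12-W_2/700\le\frac12-10^{-6}$.

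\step{Property \textup{(P4)}}
The phase $\sum_jk_j\Phi_{I_j}$ is a sum of quadratic polynomials in $t_1$ and in $t_2$. By~\eqref{eqn:params}, their second derivatives have magnitude $(\frac12+O(\delta^2))V_q$, and the gradient at the centre of $I$ is within $O(\delta^2)$ of the centre of $\Omega(\ell)$. Apply Lemma~\ref{lem:chirp} in each variable, with $\abs W=(\frac12+O(\delta^2))\Lambda/V_q$. This gives $\abs{\widehat f_\ell}\le(2+O(\delta))\alpha_X/(\Lambda V_q)$, and the first claim follows from~\eqref{eqn:alpha}. The tail bound of the lemma applies to $\widehat f_\ell(\Lambda\xi)$ once a coordinate of $\xi$ is at distance $\frac14-\frac\delta2+O(\delta^2)$ from that of the centre of $\Omega(\ell)$. Summing it gives the second claim.

\step{Property \textup{(P5)}}
The terms for $k$ and $-k$ are conjugate, so the sum is real. Let $I_1\supset\dots\supset I_q$ be all the windows of positive level containing $t$; if there are none, the sum is zero. Define recursively
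\[
z_j=\Lambda\Phi_{I_j}(t)+\tau_{I_j}y/P+\varphi_{I_j,X_j}+\tfrac12\operatorname{rec}(I_j,X_j)\cdot v_j\in\T,
\]
where $X_j$ is the cube containing $(z_1,\dots,z_{j-1})$ and $v_j$ is the $j$th register of $v$. For any cube $X$ of level $j$, the pulses $(I_j,X,k)$ contribute $g_{I_j}(t)\Delta_X(z^X)$ up to a negligible error, where $z^X$ is given by the same formula with the ancestors of $X$ in place of $X_1,\dots,X_j$. If $X\ne X_j$, then $\Delta_X(z^X)=0$, as we see by looking at the first level at which the ancestors differ. Up to a negligible error, therefore,
\[
\Sigma(t,y,v)=(1-g_{I_q}(t))\,S_{q-1}(z)+g_{I_q}(t)\,S_q(z),
\]
which lies in $[-1,1]$. If $t$ is in the core of a window of level $L$, this equals $S_L(z)$ with $z$ uniform in $\T^L$. These cores have total area $(1-6\delta)^{2L+2}$, so~\eqref{eqn:energy} completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:model}}
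\label{sec:model}

Take $P$ and $\cL$ from Proposition~\ref{prop:pulses}, and put $r=\lceil10^{12}\log(P/\delta)\rceil$, which is tame. Indices $i$ are read modulo $r$. An \emph{item} is a tuple $(\ell_1,\dots,\ell_r)\in\cL^r$, and its type is $a=(a(\ell_1),\dots,a(\ell_r))$. Call it \emph{strong} if more than $r/2$ of its pulses are good, and \emph{weak} otherwise.

Let $D_0$ be the largest $d(\ell)$ and put $m=2D_0+1$. Choose a tame $D_1\ge rm$ with $2^{-D_1}\abs\cL^r\le\delta$. We apply Lemma~\ref{lem:routing} to the types of items, with the following data.
\begin{itemize}
\item For $1\le i\le r$ and $1\le j\le D_0$, there is a function $s_{i,j}$ which is $1$ exactly when $j>d(\ell_i)$. There are $D_1$ further functions, each of which is $1$ exactly when the item is weak.
\item For a strong item, $\sigma_i(a,b)$ is the word of $\ell_i$ followed by the pairs $b_{i,j}$ with $j>d(\ell_i)$. For a weak item, $(\sigma_1,\dots,\sigma_r)$ consists of the first $rm$ bits of the last $D_1$ pairs of $b$.
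\end{itemize}
These maps are simple by (P1). For a strong item, $b\mapsto(\sigma_i(a,b))_i$ is injective on $\cS(a)$, while for a weak item it takes all values equally often. Moreover,
\begin{equation}
\abs{\cS(a)}=\mu\,2^{rm}\prod_iw(\ell_i),\quad\text{where }\mu=\begin{cases}1&\text{for a strong item}\\4^{D_1}&\text{for a weak item.}\end{cases}\label{eqn:S}
\end{equation}

For each $i$, apply Lemma~\ref{lem:legendre} to $\nu_i$ and $P$, obtaining $Q_i'$, $Q_i''$ and functions $\psi^{(i)}$. Let $\Lambda$ be the largest integer such that
\[
n_0:=\abs\cR\,n_1\le n,\quad\text{where }n_1:=\prod_i\Lambda^2Q_i'Q_i''.
\]
By the choice of $c_0$, we have $\Lambda\ge\exp(\sqrt{\log n})$ and $n_0\ge(1-\delta)n$. Also $n_1\le\delta n$.

Let $x=(x_1,\dots,x_r)$, where $x_i=(x_i',x_i'')$ runs over the integer points of $[0,\Lambda Q_i')\times[0,\Lambda Q_i'')$, and put $t_i=(x_i'/(\Lambda Q_i'),x_i''/(\Lambda Q_i''))$. Take an independent copy $(f_\ell^{R,i})_\ell$ of the random family $(f_\ell)_\ell$ for each $R\in\cR$ and each $i$. Define the array
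\begin{equation}
U_R(x)=\sum_{(\ell_1,\dots,\ell_r)}\ \sum_\beta\widehat\chi_{R,a}(\beta)\prod_i\psi^{(i)}_{\beta_i}(x_i)\,e\big(\tau(\ell_i)x_i''/P\big)\,f^{R,i}_{\ell_i}(t_{i-1}).\label{eqn:array}
\end{equation}
Read each array in lexicographic order as a sequence of length $n_1$, and concatenate these sequences. Let $U$ be the polynomial with the resulting $n_0$ coefficients. The position of an entry within a block is a linear function of $x$. Hence, on the unit circle, $U$ is a sum of Fourier transforms of the arrays $U_R$, all taken at the same point of $\T^{2r}$ and multiplied by numbers of magnitude $1$.

\step{The coefficients}
Fix $R$ and $x$, and suppose first that all the values $\psi^{(i)}_{j,0}(x_i)$ and $\psi^{(i)}_{j,1}(x_i)$ are $\pm1$. Then $\prod_i\psi^{(i)}_{\beta_i}(x_i)$ is, up to sign, a character in $\beta$. By Lemma~\ref{lem:routing}(i),
\[
U_R(x)=\pm\prod_i\Sigma^{R,i}(t_{i-1},x_i'',v_i)
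\]
for certain nonrandom $v_i$, where $\Sigma^{R,i}$ is the sum in (P5) formed from the copy indexed by $R$ and $i$. So $U_R(x)$ is real and $\abs{U_R(x)}\le1+\delta$. This argument applies to any assignment of signs to the values $\psi^{(i)}_{j,0}(x_i)$ and $\psi^{(i)}_{j,1}(x_i)$. Since~\eqref{eqn:array} is affine in each of them, the conclusion also holds when some are zero.

By (P5) and independence, $\E U_R(x)^2\ge1-O(r\eps)$ for all but a proportion $O(r\eps)$ of the points $x$. Markov's inequality then shows that, with probability at least $\frac12$,
\begin{equation}
\sum_{R,x}U_R(x)^2\ge(1-O(r\eps))n.\label{eqn:mass}
\end{equation}

\step{The transform of one term}
Fix a point of $\T^{2r}$, and write its $i$th pair of coordinates as $(\xi_i'/Q_i',\xi_i''/Q_i'')$ with $\xi_i\in\R^2$. Fix $R$ and an item. The corresponding term of~\eqref{eqn:array} is the product of the functions $f_{\ell_i}^{R,i}$ and a periodic function. Let $c(k_1,\dots,k_r)$, for $k_i\in\Z^2$, be the Fourier coefficients of the latter, extended periodically. By Poisson summation, the transform of the term is
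\[
n_1\sum_{k_1,\dots,k_r}c(k_1,\dots,k_r)\prod_i\widehat f^{\,R,i}_{\ell_i}\big(\Lambda(\xi_{i-1}-k_{i-1})\big).
\]
By (P4), up to a negligible error only one summand matters, namely the one (if any) with
\begin{equation}
\xi_{i-1}-k_{i-1}\in\Omega(\ell_i)\quad\text{for all $i$}.\label{eqn:shift}
\end{equation}
The point $k_i$ belongs to at most one of the spectra in Lemma~\ref{lem:legendre}. When it does, write $\beta_i(k_i)$ and $\tau_i(k_i)$ for the indices of that spectrum. The summand vanishes unless these are all defined and
\begin{equation}
\tau(\ell_i)=\tau_i(k_i)\ \text{ for all $i$},\qquad\widehat\chi_{R,a}\big(\beta_1(k_1),\dots,\beta_r(k_r)\big)\ne0.\label{eqn:address}
\end{equation}
We say that the item is \emph{present in block $R$} if~\eqref{eqn:shift} and~\eqref{eqn:address} hold for some $k_1,\dots,k_r$. By Lemmas~\ref{lem:routing}(ii) and~\ref{lem:legendre}, (P4) and~\eqref{eqn:S}, the transform of a present term has squared magnitude at most
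\begin{equation}
(1+O(r\eps))\,n_1^2\,\frac{\abs\cR\,2^{rm-\nu}}{\abs{\cS(a)}}\prod_i\frac{2^{\nu_i}P}{Q_i'Q_i''}\cdot\frac{w(\ell_i)}{P\Lambda^2}=(1+O(r\eps))\,\frac{n_0}\mu.\label{eqn:size}
\end{equation}
The transforms of all other terms are negligible, and there are only moderately many terms.

\step{The strong items}
We claim that at most one strong item is present, and that it is present in only one block. Suppose that a strong item is present. Then $\ell_i\in\cL(\xi_{i-1},\tau_i(k_i))$, and by Lemma~\ref{lem:routing}(iii) the word of $\ell_i$ is a prefix of $\pi_i(\beta_i(k_i))$. By (P2), therefore, $k_i$ determines $\ell_i$. By~\eqref{eqn:shift}, $\ell_i$ determines $k_{i-1}$. So any one $k_i$ determines the whole item, independently of the block.

Any two strong items have a position $i$ at which both have good pulses. If both are present, then by (P1) and~\eqref{eqn:shift} both have $k_{i-1}$ equal to the unique lattice point nearest to $\xi_{i-1}$. They are therefore equal. The block is unique by Lemma~\ref{lem:routing}(iii), which proves the claim.

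Write $U=\sum_R(Y_R+Z_R)$, where $Y_R$ and $Z_R$ collect the strong and the weak items of block $R$, and put $H(\theta)=\sum_R\abs{Y_R(e(\theta))}^2$. This has degree less than $n_1\le\delta n$. By the claim and~\eqref{eqn:size},
\begin{equation}
H(\theta)\le(1+O(r\eps))n,\qquad\Big\lvert\sum_RY_R(e(\theta))\Big\rvert^2=H(\theta)+O(1)\quad\text{for all $\theta$}.\label{eqn:strong}
\end{equation}

\step{The weak items}
Fix $\theta$. The variables $Z_R(e(\theta))$ are independent and centred. By~\eqref{eqn:size} and the choice of $D_1$, each is $O(\delta\sqrt n)$. By Lemma~\ref{lem:routing}(iii) and~\eqref{eqn:S}, a weak item is present in at most $4^{D_1}\prod_iw(\ell_i)$ blocks. Different items are orthogonal by (P3), so
\[
\sum_R\E\abs{Z_R(e(\theta))}^2\le2n\sum\prod_iw(\ell_i)+O(1),
\]
where the sum on the right is over the weak items that are present in some block.

Put $\gamma=10^{-6}$. Let $w'(\ell)$ be $(1+\gamma)w(\ell)$ if $\ell$ is bad, and $(1-\gamma)w(\ell)$ if $\ell$ is good. A weak item satisfies $\prod_iw(\ell_i)\le(1-\gamma^2)^{-r/2}\prod_iw'(\ell_i)$. By (P2), the sum of $w'$ over any set $\cL(\xi,y)$ is at most
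\[
1-\gamma+2\gamma(\tfrac12-\gamma)=1-2\gamma^2.
\]
In a present item, $\ell_i$ determines $k_{i-1}$ and hence the label of $\ell_{i-1}$. We may thus choose the label of $\ell_r$ in $P$ ways and then choose $\ell_r,\ell_{r-1},\dots,\ell_1$ in turn, each from a set $\cL(\xi,y)$ determined by the earlier choices. Consequently
\[
\sum\prod_iw(\ell_i)\le P\,(1-\gamma^2)^{-r/2}(1-2\gamma^2)^r\le P\,(1-\gamma^2)^r\le\delta.
\]

By Bernstein's inequality, with probability $1-o(1)$ we have $\sum_RZ_R=O(\eps\sqrt{n\log n})$ at all $4n$th roots of unity. Since this polynomial has degree less than $n$, the same bound then holds on the whole unit circle (see~\cite[p.~691]{Spencer}).

Fix an outcome for which this bound and~\eqref{eqn:mass} both hold. By~\eqref{eqn:strong},
\[
\abs{U(e(\theta))}^2=H(\theta)+O(\eps n\log n)\quad\text{for all $\theta$}.
\]
It follows that $U/(1+\delta)$, padded with zero coefficients, is an $(n,\delta^{1/3})$-model. The theorem follows with $c_1=c_0/2$.\qed

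\section{Proof of Theorem~\ref{thm:transfer}}
\label{sec:transfer}

Let $U$ be an $(n,\eta)$-model, and put $u_j=0$ for $j\notin[0,n)$. We first add Gaussian noise whose expected autocorrelations cancel those of $U$, and then round to signs. Since $\abs{U(e(\theta))}$ is even, we may assume that $H$ is even. Put
\[
D_1(\theta)=(1+\eta)n-H(\theta),\qquad D_2(\theta)=H(\theta)-\abs{U(e(\theta))}^2.
\]
Then $0\le D_1\le(1+2\eta)n$, the mean of $D_1$ is at most $3\eta n$, and $\abs{D_2}\le\eta n$. For $k\ne0$, the $k$th Fourier coefficient of $D_1+D_2$ is $-C_U(\abs k)$.

Let $T$ be the operator that multiplies the $k$th Fourier coefficient by $\abs k/N$. The expansion
\[
\abs k=\frac d2-\frac{4d}{\pi^2}\sum_{j\ge1\text{ odd}}\frac{\cos(\pi jk/d)}{j^2}\quad\text{for $\abs k\le d$}
\]
expresses $T$, on trigonometric polynomials of degree at most $d$, as a combination of translations with coefficients of total magnitude $d/N$. So $T$ has norm at most $d/N$ there with respect to the supremum norm. Taking $d=\eta n$ and $d=n$, we find that
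\[
\Big\lVert\sum_{j\ge1}T^jD_1\Big\rVert_\infty\le2\eta n,\qquad\Big\lVert\sum_{j\ge0}T^jD_2\Big\rVert_\infty\le\frac{\eta n}{1-n/N}\le2\sqrt\eta\,n.
\]
Therefore the even trigonometric polynomial
\[
\sigma=3\sqrt\eta+\frac1N\sum_{j\ge0}T^j(D_1+D_2)
\]
satisfies $0\le\sigma\le2$ and $\int\sigma=O(\sqrt\eta)$, and
\begin{equation}
(N-k)\,\widehat\sigma(k)=-C_U(k)\quad\text{for $0<k<N$}.\label{eqn:cancel}
\end{equation}

Let $\zeta_0,\dots,\zeta_{N-1}$ be real centred jointly Gaussian variables with $\E\zeta_j\zeta_{j'}=\widehat\sigma(j-j')$, and put $Z(z)=\sum_j\zeta_jz^j$. For $0<k<N$, equation~\eqref{eqn:cancel} gives
\[
C_{U+Z}(k)=\sum_{j=0}^{N-1}\zeta_j(u_{j+k}+u_{j-k})+\big(C_Z(k)-\E C_Z(k)\big).
\]
The coefficient sequence in the first term is a sum of two shifted segments of $(u_j)$. Since $\abs U\le2\sqrt n$ on the unit circle, the usual bound for the Dirichlet kernel shows that its Fourier transform is $O(\sqrt n\log n)$. The first term therefore has variance $O(n(\log n)^2\int\sigma)=O(\sqrt\eta\,n(\log n)^2)$. By the formula for Gaussian fourth moments and the Cauchy--Schwarz inequality, the second term has variance at most $2N\int\sigma^2=O(\sqrt\eta\,n)$.

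Put $s=\eta^{1/4}\log n$. By the Gaussian tail bounds, there is an outcome such that $\abs{\zeta_j}\le s$ for all $j$ and
\[
C_{U+Z}(k)=O\big(\eta^{1/4}\sqrt n\,(\log n)^2\big)\quad\text{for $0<k<N$}.
\]
The polynomial $V=(U+Z)/(1+s)$ satisfies the same bound. Its coefficients $v_j$ lie in $[-1,1]$, and $\sum_{j<N}(1-v_j^2)=O(sn)$.

Now choose independent signs $a_0,\dots,a_{N-1}$ with $\E a_j=v_j$, and let $A$ be the corresponding Littlewood polynomial. The variables $y_j=a_j-v_j$ are centred, have magnitude at most $2$, and have total variance $O(sn)$. With $v_j=0$ outside $[0,N)$, we have
\[
C_A(k)-C_V(k)=\sum_{j=0}^{N-1}y_j(v_{j+k}+v_{j-k})+\sum_{j=0}^{N-k-1}y_jy_{j+k}.
\]
Split the last sum according to the parity of $\lfloor j/k\rfloor$. The right-hand side then consists of three sums of independent bounded centred variables, each of total variance $O(sn)$. By Bernstein's inequality, there is a choice of signs for which all of them are $O(\sqrt{sn\log n})$ for all $k$. Hence
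\[
M(A)=O\big(\eta^{1/4}\sqrt n\,(\log n)^2+\eta^{1/8}\sqrt n\,\log n\big).
\]
Since $\eta\le(\log n)^{-100}$, this is at most $\eta^{1/9}\sqrt N$ for all sufficiently large $n$.\qed

\section{Proof of Theorem~\ref{thm:main}}
\label{sec:main}

Let $N$ be large, and put $\eta=\exp(-(\log N)^{c_1/2})$ and $n=\lfloor N/(1+\sqrt\eta)\rfloor$. The conditions defining a model become weaker as $\eta$ increases, so Theorem~\ref{thm:model} supplies an $(n,\eta)$-model. Theorem~\ref{thm:transfer} now gives
\[
M_N\le\sqrt N\exp\big(-\tfrac19(\log N)^{c_1/2}\big),
\]
and the theorem follows with $c=c_1/3$.\qed

\end{document}
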